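# The exact price of tolerance in testing discrete distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of deciding whether two distributions on $k$ symbols are $\epsilon_1$-close or $\epsilon_2$-far in $\ell_1$ distance, when one of them is known (identity testing) or when both are sampled (closeness testing). Canonne, Jain, Kamath and Li (2022) determined the sample complexity up to a factor $\log k$ and asked how to remove this factor. We determine both sample complexities up to universal constants, for every $k$, all $0\le\epsilon_1<\epsilon_2\le1$ and every error probability at most $1/3$. Neither of the earlier bounds is tight in general. We also find, up to universal constants, the separation radius of tolerant identity testing for each reference distribution. All our tests use one statistic, whose mean is squeezed between two bounds that serve different hypotheses.

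## 1. Introduction

This paper is about *tolerant* testing of discrete distributions (Parnas et al., 2006), in which the null hypothesis says that two distributions are close rather than equal.

The two extreme cases are well understood. Without tolerance, identity testing needs about $\sqrt k$ observations and closeness testing about $k^{2/3}$ (Paninski, 2008; Chan et al., 2014; Valiant and Valiant, 2017). With a tolerance comparable to the separation, both need about $k/\log k$ (Valiant and Valiant, 2011; Jiao et al., 2018). Canonne et al. (2022) treated the range in between, with upper and lower bounds that differ by a factor $\log k$, and left the removal of this factor open. Logarithmic gaps are also present in the Gaussian version of the problem (Kania et al., 2025).

We close the gap for discrete distributions. Our starting point is an idea that Carpentier (2013) used to test $L_p$ smoothness in Gaussian noise. To test a hypothesis on a non-smooth functional, one need not estimate the functional accurately. It is enough to correct the bias of a statistic until its mean has an upper bound that is harmless under the null and a lower bound that is useful under the alternative. We build such a statistic in the Gaussian model, with a tunable resolution, and transfer it exactly to Poisson counts. Matching lower bounds show that nothing is lost.

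Section 2 fixes the setting and Section 3 states the results. Sections 4 to 6 contain the construction of the statistic and the upper bounds. Sections 7 and 8 contain the lower bounds.

## 2. Setting

The letters $c,C$ denote positive universal constants that may change from line to line. The symbols $\lesssim,\gtrsim,\asymp$ hide such constants.

### 2.1 Testing problems

Let $p,q$ be probability vectors on $\{1,\dots,k\}$, with $k\ge2$. We test
$$H_0:\|p-q\|_1\le\epsilon_1\qquad\text{against}\qquad H_1:\|p-q\|_1\ge\epsilon_2 .$$
Tests may be randomised. A test has *error* $\delta$ if it is wrong with probability at most $\delta$ at each point of $H_0\cup H_1$.

In *closeness testing* we have $n$ independent observations from each of $p$ and $q$. Let $n_{\rm cl}(k,\epsilon_1,\epsilon_2,\delta)$ be the least $n$ for which a test of error $\delta$ exists. In *identity testing*, $q$ is known. Let $n_{\rm id}(k,\epsilon_1,\epsilon_2,\delta)$ be the least $n$ that suffices for every $q$. Clearly $n_{\rm id}\le n_{\rm cl}$. Unless stated otherwise,
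$$\Delta=\epsilon_2-\epsilon_1,\qquad t=\epsilon_1/\epsilon_2,\qquad \rho=t/\Delta,\qquad \ell=\lceil\log(1/\delta)\rceil .$$

For a fixed $q$, the *separation radius* $\epsilon^*(q,n,\epsilon_1)$ is the infimum of the $\epsilon_2>\epsilon_1$ for which an identity test with $n$ observations and error $1/3$ exists.

### 2.2 Observation scheme

A sample of size ${\rm Poi}(x)$ from $p$ is equivalent to independent counts with laws ${\rm Poi}(xp_i)$. We move between fixed and Poisson sample sizes with the Chernoff bounds
$$\Pr({\rm Poi}(n/10)>n)\le e^{-1.4n},\qquad \Pr({\rm Poi}(x)<n)\le e^{-5n}\quad(x\ge10n).\tag{2.1}$$
We also use the following form of Markov's inequality. If $\log \mathbf Ee^{\pm\theta(S-\mathbf ES)}\le\theta^2V$ for some $\theta>0$, then for either sign
$$\Pr\big(\pm(S-\mathbf ES)\ge\theta V+3\ell/\theta\big)\le e^{-3\ell}.\tag{2.2}$$

## 3. Main Results

### 3.1 A statistic with a squeezed mean

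**Theorem 3.1.** *There are universal constants $c_0,C_0$ and, for each $T\ge1$, a function $\phi_T:\mathbb N^2\to\mathbb R$ with the following properties. Let $X\sim{\rm Poi}(\lambda)$ and $Y\sim{\rm Poi}(\mu)$ be independent. Put $h=\mathbf E\phi_T(X,Y)$, $D=|\lambda-\mu|$, $v=\sqrt\lambda+\sqrt\mu$ and $\nu=\lambda+\mu$. Then*
$$\max\Big\{D-\frac{4v}T,\ \frac{D^2}{64(D+v/T+T^{-2})}\Big\}\le h\le D,\tag{3.1}$$
*and for $|\theta|\le c_0e^{-2T^2}$,*
$$\log\mathbf Ee^{\theta(\phi_T(X,Y)-h)}\le C_0\theta^2\min(\nu,T^4\nu^2)\exp\Big(C_0\min\{T^2,(T^4\nu)^{1/3}\}\Big).\tag{3.2}$$

The upper bound in (3.1) has no additive error and is used under $H_0$. The lower bound is used under $H_1$. The proof is in Section 4.

### 3.2 Previous results regarding tolerant testing

**Theorem 3.2 (Canonne, Jain, Kamath and Li (2022)).** *Let $\delta=1/5$, $\epsilon_1\le c\epsilon_2$ and $\rho_0=\epsilon_1/\epsilon_2^2$. Put $n_0=\sqrt k/\epsilon_2^2$ for identity testing and $n_0=\sqrt k/\epsilon_2^2+k^{2/3}/\epsilon_2^{4/3}$ for closeness testing. The sample complexity $n$ of either problem satisfies*
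$$n_0+\frac{k(\rho_0+\rho_0^2)}{\log k}\lesssim n\lesssim n_0+k(\rho_0+\rho_0^2).$$

The same paper gives bounds for a fixed $q$ that match up to polylogarithmic factors. For $\epsilon_1=0$, the separation radius for a fixed $q$ is known up to constants (Valiant and Valiant, 2017; Balakrishnan and Wasserman, 2019; Chhor and Carpentier, 2020). So is the dependence of $n_{\rm id}$ and $n_{\rm cl}$ on $\delta$ (Diakonikolas et al., 2018, 2021). Our proofs do not use these results.

### 3.3 Sharp bounds

#### 3.3.1 Closeness testing

**Theorem 3.3.** *For real $x\ge1$ let*
$$N_{\rm cl}(x)=\frac{\sqrt x}{\epsilon_2^2}+\frac{x^{2/3}}{\epsilon_2^{4/3}}+\frac{x(\rho+\rho^2)}{\log\big(e+xt^3(t+\epsilon_2)\big)} .$$
*For all $k\ge2$, $0\le\epsilon_1<\epsilon_2\le1$ and $0<\delta\le1/3$,*
$$n_{\rm cl}(k,\epsilon_1,\epsilon_2,\delta)\asymp\ell\,N_{\rm cl}\big(\max(1,k/\ell)\big).$$

The proof is in Section 5 (upper bound) and Section 8 (lower bound).

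#### 3.3.2 Identity testing

Write $s(\mu,u)=\sqrt{\mu/u}+1/u$. For $\mu,m>0$ and $t\in[0,1]$ define
$$L=\log\Big(e+\frac{t^3m}{\sqrt\mu}\Big),\qquad \bar L=\log(e+tm),\qquad U=\min\Big\{\bar L,\ L+\sqrt{L^3/\mu}\Big\},\tag{3.3}$$
$$b=(\mu^2/m)^{1/3},\qquad a(\mu,m,t)=b+t\,s(\mu,U).\tag{3.4}$$
Section 7 shows that $a$ is the size of a perturbation that can be hidden at a symbol with expected count $\mu$. The function $a$ is *stable*: if its arguments change by bounded factors, so does its value. This holds because $L$ and $\bar L$ are at least $1$ and change by bounded amounts.

**Theorem 3.4.** *Let $q_1\ge\dots\ge q_k$, $n\ge1$ and $0\le\epsilon_1\le1$. Let $\bar\epsilon$ be the least $\epsilon\ge\max(\epsilon_1,1/n)$ such that*
$$\sum_{i\ge2:\,q_i>0}\min\big\{nq_i,\ a(nq_i,n\epsilon,\epsilon_1/\epsilon)\big\}\le n\epsilon.\tag{3.5}$$
*Then $\epsilon^*(q,n,\epsilon_1)\asymp\bar\epsilon$.*

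Both sides of (3.5) are continuous in $\epsilon$ and the inequality holds at $\epsilon=1$, so $\bar\epsilon\le1$ is well defined. The proof is in Sections 6 and 7. For the worst $q$ we have a closed form, proved in Sections 6 and 8.

**Theorem 3.5.** *For real $x\ge1$ let $\Lambda=\log(e+xt^4)$ and*
$$N_{\rm id}(x)=\frac{\sqrt x}{\epsilon_2^2}+\frac{x(\rho+\rho^2)}{\log(e+xt^2)}+\frac{x\rho^2}{\Lambda}\min\Big\{1,\frac{1+\rho}\Lambda\Big\}^2 .$$
*For all $k\ge2$, $0\le\epsilon_1<\epsilon_2\le1$ and $0<\delta\le1/3$,*
$$n_{\rm id}(k,\epsilon_1,\epsilon_2,\delta)\asymp\ell\,N_{\rm id}\big(\max(1,k/\ell)\big).$$

### 3.4 Discussion

**Neither bound of Theorem 3.2 is tight.** Take $\delta=1/5$, $\epsilon_2=(\log k/k)^{1/4}$ and $\epsilon_1=\epsilon_2^2$. Theorem 3.2 gives the upper bound $k$ for both problems, and the lower bounds $k/(\log k)^{1/2}$ for identity and $k/(\log k)^{1/3}$ for closeness. The true orders are
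$$n_{\rm id}\asymp\frac k{(\log\log k)^3},\qquad n_{\rm cl}\asymp\frac k{\log\log k}.$$
In particular the cost of tolerance differs between the two problems.

**Extreme cases.** For $\epsilon_1=0$ we recover the known high-confidence sample complexities. If $t$ is at least a positive constant, then
$$N_{\rm id}(x)\asymp N_{\rm cl}(x)\asymp\frac{x}{\Delta^2\log(e+x)},\tag{3.6}$$
which agrees with the known cost of estimating $\|p-q\|_1$ to within $\Delta$.

**Scope.** The range $\epsilon_2\le1$ is that of Canonne et al. (2022). Theorems 3.3 and 3.5 allow arbitrarily small $\Delta$ and $\delta$. Theorem 3.4 is for error $1/3$, and it gives the order of $\epsilon^*$, not that of $\epsilon^*-\epsilon_1$.

**Origin of the ingredients.** The separate use of two bounds on the mean comes from Carpentier (2013). The chi-square statistic of Canonne et al. (2022) obeys bounds comparable to our case $T=1$. Correcting cosines for Gaussian noise goes back to Lepski et al. (1999). Jiao et al. (2018) approximate the two factors of $|\lambda-\mu|=|\sqrt\lambda-\sqrt\mu|(\sqrt\lambda+\sqrt\mu)$ separately near the origin. Here the classical Poisson representation of the noncentral chi-square law lets us use this factorisation on the whole quadrant, with no sample splitting.

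Our lower bounds combine perturbations in the style of Paninski (2008) with moment matching (Wu and Yang, 2016). The dual problem of Lemma 7.1, a polynomial confined to a wedge, is a variant of the one in Canonne et al. (2022). The sharp logarithms come from the choice of interval and of reference measure in the chi-square bound.

## 4. Proof of Theorem 3.1

*Step 1: A Gaussian statistic.* Set
$$g(x)=\frac2\pi\int_0^T\frac{1-\cos\omega x}{\omega^2}\,d\omega,\qquad G(x)=\frac2\pi\int_0^T\frac{1-e^{\omega^2/2}\cos\omega x}{\omega^2}\,d\omega .$$
For $\xi\sim\mathcal N(0,1)$ we have $\mathbf EG(x+\xi)=g(x)$. With $T=\infty$ the first formula gives $|x|$. Also $1-\cos y\ge2y^2/\pi^2$ for $|y|\le\pi$. Hence
$$\max\big\{|x|-2/T,\ \tfrac18\min(|x|,Tx^2)\big\}\le g(x)\le|x|.\tag{4.1}$$

*Step 2: Transfer to Poisson counts.* The function
$$F(z,w)=G\Big(\frac{z-w}{\sqrt2}\Big)G\Big(\frac{z+w}{\sqrt2}\Big)$$
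is symmetric, and even in each variable. Define
$$\phi_T(x,y)=\mathbf EF(\chi_{2x+1},\chi'_{2y+1}),$$
where $\chi_j,\chi'_j$ are independent chi variables with $j$ degrees of freedom.

If $X\sim{\rm Poi}(\lambda)$, then $\chi^2_{2X+1}$ has the law of $(\sqrt{2\lambda}+\xi)^2$: both have Laplace transform $(1+2u)^{-1/2}e^{-2\lambda u/(1+2u)}$. Since $F$ is even, $h=\mathbf EF(\sqrt{2\lambda}+\xi,\sqrt{2\mu}+\xi')$ with $\xi'$ an independent copy of $\xi$. The variables $(\xi\pm\xi')/\sqrt2$ are independent standard Gaussians, so
$$h=g(\sqrt\lambda-\sqrt\mu)\,g(\sqrt\lambda+\sqrt\mu).\tag{4.2}$$
For $v>0$ we have $|\sqrt\lambda-\sqrt\mu|=D/v\le v$. Thus (4.1) gives $D-4v/T\le h\le D$ and $h\ge\frac1{64}\min(D,TD^2/v,T^2D^2)$. This proves (3.1), the case $v=0$ being trivial.

*Step 3: Bounded increments.* Let $B=Te^{T^2/2}$. Then $|G(0)|\le B$ and $|G''|\le B$. Apply the second mean value theorem, with the increasing weight $e^{\omega^2/2}$, to
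$$G'(x)=\frac2\pi\int_0^Te^{\omega^2/2}\frac{\sin\omega x}\omega\, d\omega,\qquad G''(x)=\frac2\pi\int_0^Te^{\omega^2/2}\cos\omega x\,d\omega .$$
It gives $|G'|\lesssim B$ and $|G''(x)|\lesssim B/(1+|x|)$. Hence also $|G(x)|\lesssim B(1+|x|)$.

We claim that $|\partial_zF|\lesssim B^2|z|$. If $|z|\ge\max(1,|w|/2)$, this follows from $|\partial_zF|\lesssim B^2(1+|z|+|w|)$. On the remaining interval of $z$ we have $1+|z-w|\asymp1+|z+w|$, so $|\partial_z^2F|\lesssim B^2$. The claim then follows from $\partial_zF(0,w)=0$.

Thus $F$ is $CB^2$-Lipschitz as a function of $z^2$, and likewise of $w^2$. We can realise $\chi^2_{2x+3}$ as $\chi^2_{2x+1}$ plus an independent $\chi_2^2$. Therefore $\phi_T$ changes by at most $M=Ce^{2T^2}$ when one argument increases by one. As $\phi_T(0,0)=g(0)^2=0$, we also have $|\phi_T(x,y)|\le M(x+y)$.

*Step 4: Second moment for small intensities.* The Taylor coefficients of $g$ are dominated in absolute value by those of $(\cosh Tx-1)/T$. The right side of (4.2) is even in $\sqrt\lambda$ and in $\sqrt\mu$, so $h=\sum c_{ij}\lambda^i\mu^j$ is entire. Comparison with $(\cosh2Tx-1)^2/T^2$ shows that $c_{ij}=0$ for $i+j\le1$, and that
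$$\sum_{i+j=d}|c_{ij}|\le \frac{(4T)^{2d}}{T^{2}(2d)!}.$$
Comparing coefficients in $e^{\lambda+\mu}h$ gives $\phi_T(x,y)=\sum c_{ij}(x)_i(y)_j$, where $(x)_i$ is the falling factorial. Let $N=X+Y$. Then $(X)_i(Y)_j\le(N)_{i+j}$, and
$$\mathbf E(N)_d^2=\nu^d\,\mathbf E(N+d)_d\le\nu^d(\nu+d)^d .$$
By Minkowski's inequality and $(2d)!\ge(2d/e)^{2d}$,
$$(\mathbf E\phi_T^2)^{1/2}\le \frac1{T^2}\sum_{d\ge2}\Big[\Big(\frac{CT^2\nu}{d^2}\Big)^d+\Big(\frac{CT^2\sqrt\nu}{d^{3/2}}\Big)^d\Big].$$
For $\beta\in\{3/2,2\}$, the sum $\sum_{d\ge2}(y/d^\beta)^d$ is at most $Cy^2$ if $y\le1$. It is always at most $(\sum_d y^{d/\beta}/d!)^\beta=e^{\beta y^{1/\beta}}$.

Put $K=(T^4\nu)^{1/3}$. If $\nu\le2T^2$, then $\nu\lesssim K$ and $T\sqrt\nu\lesssim K$, so $\mathbf E\phi_T^2\lesssim T^4\nu^2e^{CK}$. Since $T^4\nu^2=\nu K^3$, we get
$$\mathbf E\phi_T^2\lesssim\min(\nu,T^4\nu^2)\,e^{CK}\qquad(\nu\le2T^2).\tag{4.3}$$

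*Step 5: Conclusion.* Let $|\theta|\le1/(2M)$. If $\nu\le T^2$, then
$$\log\mathbf Ee^{\theta(\phi_T-h)}\le\mathbf E[e^{\theta\phi_T}-1-\theta\phi_T]\le\theta^2\,\mathbf E[\phi_T^2\,2^N].$$
The last expectation is $e^\nu$ times the second moment of $\phi_T$ at intensities $(2\lambda,2\mu)$. As $\nu\le K$, (4.3) gives (3.2).

If $\nu>T^2$, replace $X$ and $Y$ by sums of $j$ independent Bernoulli variables with means $\lambda/j$ and $\mu/j$. The Doob martingale of $\phi_T$ has increments bounded by $M$, with conditional variances at most $M^2\lambda/j$ or $M^2\mu/j$. Since $e^x\le1+x+x^2$ for $|x|\le1$, its centred cumulant generating function is at most $\theta^2M^2\nu$. Letting $j\to\infty$ gives (3.2). ∎

## 5. Proof of Theorem 3.3 (upper bound)

### 5.1 Definition of the test statistic

By adding empty symbols we may assume $\bar k:=k/\ell\ge1$. Let $A$ be a large constant, $\bar n=AN_{\rm cl}(\bar k)$ and $n=\ell\bar n$. We use independent counts $X_i\sim{\rm Poi}(np_i)$ and $Y_i\sim{\rm Poi}(nq_i)$. By (2.1), $\lceil10n\rceil$ observations from each law provide them, except with probability $2e^{-14\ell}$. In this section put
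$$L=\log\big(e+\bar kt^3(t+\epsilon_2)\big),\qquad T^2=\max\Big(1,\frac L{4C_0+8}\Big),\qquad S=\sum_i\phi_T(X_i,Y_i).$$
Apply (3.2) and (2.2) with $\theta=c_0e^{-2T^2}\bar n^{-1/2}$ and $V=2C_0ne^{C_0T^2}$. For either sign, with probability at least $1-e^{-3\ell}$,
$$\pm(S-\mathbf ES)/n\le Ce^{L/4}\bar n^{-1/2}.\tag{5.1}$$

### 5.2 Study of the test

Let $\eta=\bar k/(\bar nT^2)$. The last term of $N_{\rm cl}$ gives $\eta(\rho+\rho^2)\lesssim1/A$. Hence
$$\rho(\sqrt\eta+\eta)\lesssim A^{-1/2}.\tag{5.2}$$

*Null hypothesis.* By (3.1), $\mathbf ES/n\le\epsilon_1$.

*Alternative hypothesis.* We have $\sum_i(\sqrt{np_i}+\sqrt{nq_i})\le2\sqrt{nk}$. By (3.1) and the Cauchy–Schwarz inequality,
$$\mathbf ES/n\ge\max(\epsilon_2-8\sqrt\eta,\ \Gamma_1),\qquad\Gamma_1=\frac{\epsilon_2^2}{64(\epsilon_2+2\sqrt\eta+\eta)}.$$
Let $\Gamma$ be this lower bound minus $\epsilon_1$. We show that $\Gamma>0$ and $\Gamma^2\bar n\gtrsim Ae^{L/2}$ for large $A$.

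*Case 1: $t\ge1/256$.* By (5.2), $\Gamma\ge\Delta/2$. So $\Gamma^2\bar n\gtrsim A\bar k/L\gtrsim Ae^{L/2}$, because $e^L\le5\bar k$.

*Case 2: $t<1/256$.* Since $\epsilon_1/\epsilon_2^2\le\rho$, (5.2) gives $\epsilon_1/\Gamma_1\le1/4+CA^{-1/2}\le1/2$. Thus $\Gamma\ge\max(\Gamma_1/2,\epsilon_1)$. The first two terms of $N_{\rm cl}$ give
$$\Gamma_1^2\bar n\gtrsim\min\big(\epsilon_2^2\bar n,\ \epsilon_2^4\bar n^2/\bar k,\ \epsilon_2^4\bar n^3/\bar k^2\big)\ge A .$$
The third gives $\epsilon_1^2\bar n\ge A\bar kt^3(t+\epsilon_2)/L=A(e^L-e)/L$. Together these prove the claim.

*Conclusion.* Reject when $S/n\ge\epsilon_1+\Gamma/2$. For large $A$ the right side of (5.1) is below $\Gamma/2$. The error is then at most $e^{-3\ell}+2e^{-14\ell}\le\delta$. ∎

## 6. Proof of Theorems 3.4 and 3.5 (upper bounds)

### 6.1 A test adapted to the reference distribution

As in Valiant and Valiant (2017), we drop one symbol and pool the lightest ones.

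**Lemma 6.1.** *Let $\ell\ge1$ and $\max(\epsilon_1,\ell/n)\le\epsilon\le1$. Put $t=\epsilon_1/\epsilon$, $r=n\epsilon$, $m=r/\ell$, $\mu_i=nq_i$ and $a_i=a(\mu_i,m,t)$, with $a_i=0$ if $\mu_i=0$. Suppose that the numbers $\min(\mu_i,a_i)$, $i\ge2$, are each at most $m$ and have sum at most $r$. Then there is an identity test with $n$ observations and error $0.81e^{-\ell}$ for $\epsilon_2=C_1\epsilon$, where $C_1>1$ is universal.*

*Proof.* *Step 1: Definition of the test statistic.* Let $\lambda_i=np_i$ and $D_i=|\lambda_i-\mu_i|$. We use counts $X_i\sim{\rm Poi}(\lambda_i/10)$ and simulate $Y_i\sim{\rm Poi}(\mu_i/10)$. Since $e^{-3\ell}+e^{-1.4\ell}\le0.81e^{-\ell}$, by (2.1) it suffices to reach error $e^{-3\ell}$ with these counts.

Let $L_i,U_i,b_i$ be given by (3.3) and (3.4), and let $s_i=s(\mu_i,U_i)$. Put $I=\{i\ge2:a_i<\mu_i\}$, and let $J$ contain the other $i\ge2$. Define
$$S=\sum_{i\in I}w_i\,\phi_{T_i}(X_i,Y_i)+\sum_{i\in J}X_i,\qquad w_i=\frac{s_i}{a_i},\qquad T_i^2=\max(1,\gamma U_i).$$
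Note that
$$U_i\le2L_i\ \text{ if }\mu_i\ge L_i,\qquad U_i\le2\sqrt{L_i^3/\mu_i}\ \text{ otherwise}.\tag{6.1}$$
We can therefore fix a universal $\gamma\le1$ so small that
$$(C_0+2)T_i^2\le C+\bar L,\qquad C_0\min\{T_i^2,(T_i^4\mu_i)^{1/3}\}\le C+L_i/2.\tag{6.2}$$

*Step 2: Bounds on the weights.* For $i\in I$ we have $b_i<\mu_i$ and $b_i\le m$, so $1/m\le\mu_i\le m^2$. Put $y_i=m/\sqrt{\mu_i}\ge1$. Then $b_i=\sqrt{\mu_i}\,y_i^{-1/3}$ and $L_i=\log(e+t^3y_i)$. By (6.1), $s_i\ge\sqrt{\mu_i}/(2L_i^{3/2})$. Hence
$$\frac{s_i}{b_i}\ge\frac{y_i^{1/3}}{2L_i^{3/2}}\gtrsim1,\qquad\Big(\frac{a_i}{b_i}\Big)^3\ge1+\frac{t^3y_i}{8L_i^{9/2}}\gtrsim e^{L_i/2}.\tag{6.3}$$
The first inequality gives $w_i\gtrsim1$. Also $tw_i\le1$ and $w_i\le(1+\sqrt{\mu_i})/b_i\le2m$. Therefore
$$w_ie^{\bar L}\le7m.\tag{6.4}$$

*Step 3: The mean.* Let $h_i=\mathbf E\phi_{T_i}(X_i,Y_i)$ and $H=\mathbf ES$. Insert $\sqrt{\lambda_i}\le\sqrt{\mu_i}+\sqrt{D_i}$ and $\sqrt{D_i}/T_i\le D_i+T_i^{-2}$ in (3.1). This gives
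$$\min(D_i,D_i^2/s_i)\lesssim h_i\le D_i .$$
Under $H_0$ we have $\sum_iD_i\le tr$. So $\sum_Iw_ih_i\le r$ and $\sum_J\lambda_i\le2r$, and thus $H\le3r$.

For any $p$ and $i\in I$ we have $w_ih_i\gtrsim\min(D_i,D_i^2/a_i)\ge D_i-a_i$. Moreover $D_i\le\lambda_i+\mu_i$ on $J$, and $D_1\le\sum_{i\ge2}D_i$. Hence
$$n\|p-q\|_1\lesssim H+r.\tag{6.5}$$

*Step 4: The fluctuations.* By (6.2) and (6.4), the bound (3.2) applies at $\theta w_i$ whenever $|\theta|\le c/m$. Write the resulting bound as $\theta^2V_i$.

Suppose $\lambda_i\le2\mu_i$, so that the total intensity $(\lambda_i+\mu_i)/10$ is at most $\mu_i$. We have $s_i^2\min(\mu_i,U_i^2\mu_i^2)\le4\mu_i^2$. So (6.2) and (6.3) give
$$V_i\lesssim\frac{\mu_i^2}{a_i^2}\Big(\frac{a_i}{b_i}\Big)^3=ma_i .$$
Suppose instead $\lambda_i>2\mu_i$. Then $\lambda_i+\mu_i\le3D_i$ and $s_i\le2+D_i$, so $h_i\gtrsim\min(D_i,D_i^2)$. By (6.2) and (6.4),
$$V_i\lesssim w_i^2e^{\bar L}\min(D_i,D_i^2)\lesssim mw_ih_i .$$
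The sum over $J$ is Poisson and contributes at most $\theta^2H$. So (2.2) applies with $V=Cm(r+H)$. Take $\theta=c/m$ with $c$ small. For either sign, $\pm(S-H)\le H/2+Cr$ with probability at least $1-e^{-3\ell}$.

*Step 5: Conclusion.* With this probability, $S\le C'r$ under $H_0$ for a universal $C'$. By (6.5), with the same probability $S>C'r$ when $\|p-q\|_1\ge C_1\epsilon$ and $C_1$ is large. We reject when $S>C'r$. ∎

Taking $\ell=1$ and $\epsilon=\bar\epsilon$ proves the upper bound in Theorem 3.4, since $0.81/e<1/3$.

### 6.2 Evaluation for a flat reference distribution

**Lemma 6.2.** *Let $x\ge1$, $t=\epsilon_1/\epsilon_2\le1/2$ and $\Psi(\mu)=a(\mu,x\mu\epsilon_2,t)/(\mu\epsilon_2)$. There is $\mu^*\asymp N_{\rm id}(x)/x$ such that $\Psi(\mu)\lesssim(\mu^*/\mu)^{1/4}$ for $\mu\ge\mu^*$, and $\Psi(\mu)\gtrsim(\mu^*/\mu)^{1/4}$ for $\mu\le\mu^*$.*

*Proof.* As $t\le1/2$, we may replace $\rho$ by $t/\epsilon_2$. Put
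$$f(z)=\rho z^{-1/2}+\rho z^{-1}.\tag{6.6}$$
Then $\Psi=\Psi_0+\max(\Psi_1,\Psi_2)$, where
$$\Psi_0=(x\mu^2\epsilon_2^4)^{-1/3},\qquad\Psi_1=f(\mu\bar L),\qquad\Psi_2=f\big(\mu L+\sqrt{\mu L^3}\big).$$
The function $\Psi_0$ equals $1$ at $\mu_0=1/(\sqrt x\,\epsilon_2^2)$, which settles the case $t=0$.

For $t>0$ we have $f(\rho+\rho^2)\asymp1$, $\bar L=\log(e+xt^2\mu/\rho)$ and $L=\log(e+xt^4\sqrt\mu/\rho)$. Each $\mu^{1/4}\Psi_j(\mu)$ is non-increasing. It is thus enough to find points $\mu_j$ with $\Psi_j(\mu_j)\asymp1$ and to take $\mu^*=\max_j\mu_j$. We use the fact that $\log(e+zu)\asymp\log(e+z)$ when $(\log(e+z))^{-3/2}\le u\le1$.

Let $\Lambda_1=\log(e+xt^2(1+\rho))$ and $\mu_1=(\rho+\rho^2)/\Lambda_1$. At $\mu_1$ we have $\bar L\asymp\Lambda_1$, so $\Psi_1\asymp1$.

Let $u=\min\{1,(1+\rho)/\Lambda\}$ and $\mu_2=\rho^2u^2/\Lambda$. At $\mu_2$ we have $L\asymp\Lambda$. So $\mu L+\sqrt{\mu L^3}\asymp\rho^2u^2+\rho u\Lambda\asymp\rho+\rho^2$, and $\Psi_2\asymp1$.

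It remains to replace $\Lambda_1$ by $\Lambda_2=\log(e+xt^2)$. We have $\Lambda\le\Lambda_2\le\Lambda_1\le\Lambda_2+\log(1+\rho)$. If $1+\rho\le\max(2,\Lambda)$, then $\Lambda_1\asymp\Lambda_2$. Otherwise $\mu_1\le(\rho+\rho^2)/\Lambda_2\le2\mu_2$. In both cases $\mu^*\asymp N_{\rm id}(x)/x$. ∎

### 6.3 Conclusion for Theorem 3.5

If $t\ge1/(2C_1)$, the upper bound follows from Section 5 and (3.6). Assume $t<1/(2C_1)$ and, as before, $k\ge\ell$.

We first flatten $q$, as in Goldreich (2016) and Diakonikolas and Kane (2016). Average both $p$ and $q$ with the uniform law. Then split symbol $i$ uniformly into $\lceil(kq_i+1)/2\rceil$ new symbols. Both operations can be carried out on the observations, and together they halve $\|p-q\|_1$ exactly. The new reference law has at most $2k$ symbols, each of mass in $[1/(2k),1/k]$.

Apply Lemma 6.1 with tolerance $\epsilon_1/2$, with $\epsilon=\epsilon_2/(2C_1)$, and with $n=\lceil Ak\mu^*\rceil$, where $\mu^*$ corresponds to $x=k/\ell$. By Lemma 6.2 and stability, $a_i\lesssim A^{-1/4}n\epsilon/k$. For large $A$ we get $a_i\le n\epsilon/(2k)$ and $n\epsilon\ge\ell$, so the assumptions of the lemma hold. Finally $n\asymp\ell N_{\rm id}(k/\ell)$. ∎

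## 7. Proof of Theorem 3.4 (lower bound)

For a random $Z\ge0$, we write ${\rm Poi}(Z)$ for the Poisson mixture. Let ${\rm Poi}_z(x)=e^{-z}z^x/x!$. For a compactly supported signed measure $\zeta$ on $[0,\infty)$ and $\nu>0$, put
$$\|\zeta\|_{(\nu)}^2:=\sum_{x\ge0}\frac{\big(\int{\rm Poi}_z(x)\,d\zeta(z)\big)^2}{{\rm Poi}_\nu(x)}=\sum_{j\ge0}\frac{\big(\int(z-\nu)^jd\zeta(z)\big)^2}{j!\,\nu^j}.\tag{7.1}$$
The identity holds because $\sum_x{\rm Poi}_z(x){\rm Poi}_{z'}(x)/{\rm Poi}_\nu(x)=e^{(z-\nu)(z'-\nu)/\nu}$.

### 7.1 Hiding a perturbation at one symbol

In this subsection $\mu>0$, and $W$ is a centred random variable with $W\ge-\mu$ and $|W|\le\alpha$. A *correction* is a pair $(Z,Z')$, defined jointly with $W$, such that $\mu+Z\ge0$ and $\mu+W+Z'\ge0$. Its *cost* is $\mathbf E|Z|+\mathbf E|Z'|$. We write $\zeta$ for the law of $\mu+W+Z'$ minus the law of $\mu+Z$.

**Lemma 7.1.** *Let $L\ge1$, $\nu\in\{\mu,\max(\mu,L)\}$, $R=\sqrt{\nu L}$, $K=\lceil10L\rceil$ and $\mu'=\min(\mu,R)$. Put $\sigma=\max(\sqrt{\mu'R}/K,\,R/K^2)$. If $\tau:=\alpha/\sigma\le1/20$, there is a correction of cost at most $C\tau\alpha$ such that $\Pr(Z=0)\ge1/2$ and*
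$$\|\zeta\|_{(\nu)}^2\lesssim(\tau\alpha/R)^2e^{-10L}.$$
*Moreover $\sigma\asymp s(\mu,L)$ if $\nu=\max(\mu,L)$, and $\sigma\asymp s(\mu,L+\sqrt{L^3/\mu})$ if $\nu=\mu$.*

*Proof.* The last sentence follows by substitution in the cases $\mu\ge L$ and $\mu<L$. Note also that $\sigma\le R/K$.

*Step 1: A polynomial inequality.* Let $Q$ have degree at most $K$, and let $\|Q\|$ be its supremum norm on $\mathcal I=[-\mu',R]$. The inequalities of Markov and Bernstein state that, on $\mathcal I$,
$$|Q'(x)|\le\|Q\|\min\Big\{\frac{2K^2}{R+\mu'},\ \frac K{\sqrt{(x+\mu')(R-x)}}\Big\}.$$
Either $\sigma=R/K^2$, or $\sigma=\sqrt{\mu'R}/K\le\mu'$. In both cases $|Q'|\le2\|Q\|/\sigma$ on $\mathcal I\cap[-\sigma/2,\sigma/2]$.

Suppose that $P(x)=xQ(x)$ satisfies $|P(x)|\le|x|+\sigma/8$ on $\mathcal I$. Then $|Q|\le2$ where $|x|\ge\sigma/8$. Elsewhere, comparison with $Q(\sigma/8)$ gives $|Q|\le2+\|Q\|/2$. So $\|Q\|\le4$, and
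$$|\mathbf EP(W)|=\big|\mathbf E[W(Q(W)-Q(0))]\big|\le8\alpha^2/\sigma=8\tau\alpha .$$

*Step 2: Construction.* By the Hahn–Banach and Riesz theorems, there is a signed measure $\Xi=\Xi_+-\Xi_-$ on $\mathcal I$ with
$$\int(|x|+\sigma/8)\,d|\Xi|\le8\tau\alpha,\qquad\int x^jd\Xi=\mathbf EW^j\quad(1\le j\le K).$$
Let $e_\pm$ be the masses of $\Xi_\pm$, so that $e_++e_-\le64\tau^2\le1$. Define the probability measures
$$\pi_0=\frac{\Xi_++(1+e_-)\delta_0}{1+e_++e_-},\qquad\pi_1=\frac{{\rm Law}(W)+\Xi_-+e_+\delta_0}{1+e_++e_-}.$$
Take $Z\sim\pi_0$ and $W+Z'\sim\pi_1$, with $Z'=0$ on the first component of $\pi_1$. Then $\Pr(Z=0)\ge1/2$, and the cost is at most $8\tau\alpha+64\tau^2\alpha$.

*Step 3: Bound on the norm.* The terms of (7.1) with $j\le K$ vanish. On $\mathcal I$ we have $|\mu+x-\nu|\le R$. For $j>K$ and $\psi(x)=(\mu+x-\nu)^j$, Taylor's formula gives
$$\Big|\int\psi\,d(\pi_1-\pi_0)\Big|\le|\mathbf E\psi(W)-\psi(0)|+\int|\psi-\psi(0)|\,d|\Xi|\le j^2\alpha^2R^{j-2}+8j\tau\alpha R^{j-1}.$$
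This is at most $9j^2\tau\alpha R^{j-1}$. Finally $R^2/\nu=L$, and
$$\sum_{j>K}j^4L^j/j!\le\sum_{j>K}j^4(e/10)^j\lesssim e^{-10L}.\qquad∎$$

**Lemma 7.2.** *Let $m>0$, $t\in[0,1]$ and $\alpha\le\kappa\min\{a(\mu,m,t),m\}$, where $\kappa$ is below a universal constant. There is a correction of cost at most $C\kappa t\alpha$ such that*
$$\chi^2\big({\rm Poi}(\mu+W+Z')\,\big\|\,{\rm Poi}(\mu+Z)\big)\le C\kappa\alpha/m .$$

*Proof.* We use the notation (3.3) and (3.4), and write $s=s(\mu,U)$.

*Case 1: $b\ge ts$.* Take $Z=Z'=0$. We have $\alpha\le2\kappa b$ and $\alpha^4\le b^3m=\mu^2$. With $W'$ an independent copy of $W$,
$$\chi^2=\mathbf Ee^{WW'/\mu}-1\le\alpha^4/\mu^2\le8\kappa^3\alpha/m .$$

In the remaining cases $b<ts$, so $\alpha\le2\kappa ts$.

*Case 2: $U<\bar L$ or $\mu\ge\bar L$.* If $\mu\ge\bar L$, then $L\le\bar L\le\mu$. So in either situation $U\asymp L+\sqrt{L^3/\mu}$. Apply Lemma 7.1 with $\nu=\mu$. Then $\sigma\asymp s$ and $\tau\lesssim\kappa t$, which bounds the cost. Since $\alpha=\tau\sigma\le\tau\sqrt\mu$ and $e^L\ge t^3m/\sqrt\mu$,
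$$\chi^2\le2\|\zeta\|_{(\mu)}^2\lesssim\alpha\tau^3e^{-L}/\sqrt\mu\lesssim\kappa^3\alpha/m .$$

*Case 3: $\mu<\bar L=U$.* Apply Lemma 7.1 with $\bar L$ in place of $L$ and $\nu=R=\bar L$. Again $\tau\lesssim\kappa t$. Modify the correction: on an independent event of probability $\vartheta=\tau\alpha/R$, set both $\mu+Z$ and $\mu+W+Z'$ equal to $R$. This adds at most $3\tau\alpha$ to the cost. The null mixture now dominates $\vartheta\,{\rm Poi}(R)$, so
$$\chi^2\le\|\zeta\|_{(R)}^2/\vartheta\lesssim\tau\alpha e^{-\bar L}\lesssim\kappa\alpha/m .\qquad∎$$

### 7.2 From intensities to distributions

For a non-zero vector $x\ge0$, write $|x|=\sum_ix_i$ and $\bar x=x/|x|$. From $|y|(\bar x-\bar y)=(x-y)+(|y|-|x|)\bar x$ we get
$$\Big|\,|y|\,\|\bar x-\bar y\|_1-\|x-y\|_1\Big|\le\big||x|-|y|\big|\le\|x-y\|_1.\tag{7.2}$$

**Lemma 7.3.** *Let $n\ge1$. Let $\Pi_0,\Pi_1$ be priors on pairs of intensity vectors $(\lambda,\mu)$, independent across symbols. Suppose that the $\chi^2$ divergences between the laws of the Poisson counts at the $k$ symbols sum to at most $0.01$. Suppose also that under $\Pi_j$, with probability at least $0.9$, we have $|\lambda|,|\mu|\ge10n$ and $(\bar\lambda,\bar\mu)\in H_j$. Then no closeness test with $n$ observations has error $1/3$. If $\mu$ is one fixed vector, the same holds for identity testing with $q=\bar\mu$.*

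*Proof.* By (2.1), such a test would separate the two mixtures with each error at most $1/3+0.1+2e^{-5}<0.45$. But their total variation distance is at most $\frac12(e^{0.01}-1)^{1/2}<0.1$. ∎

**Lemma 7.4.** *There is a universal $\kappa>0$ with the following property. Let $\epsilon>0$, $\epsilon_1\le\epsilon\le1$, $m=n\epsilon$, $t=\epsilon_1/\epsilon$ and $\mu=20nq$. Let $W_i\ge-\mu_i$ be independent and centred, with $|W_i|\le\alpha_i$ and $\sum_i\alpha_i\le60m$. Assume that each non-zero $\alpha_i$ is at most $\kappa\min\{a(\mu_i,m,t),m\}$. Suppose that, with probability at least $0.95$,*
$$|\mu+W|\ge15n\qquad\text{and}\qquad\|\overline{\mu+W}-q\|_1\ge\epsilon_1+\epsilon_2 .$$
*Then no identity test for $q$ with $n$ observations has error $1/3$.*

*Proof.* Apply Lemma 7.2 independently at each symbol with $\alpha_i>0$. Let $\lambda=\mu+Z$ under $\Pi_0$ and $\lambda=\mu+W+Z'$ under $\Pi_1$. The divergences sum to at most $C\kappa$, and the costs to at most $C\kappa n\epsilon_1$.

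For small $\kappa$, both $\|Z\|_1$ and $\|Z'\|_1$ are at most $n\epsilon_1$ with probability at least $0.95$. By (7.2), the corrections then move the normalised vectors by at most $\epsilon_1$, and the total intensities by at most $n$. So Lemma 7.3 applies. ∎

### 7.3 Conclusion

By definition $\epsilon^*\ge\epsilon_1$. Next, let $p$ be the mixture of $q$ with a point mass at symbol $2$ of weight $1/(4n)$. Then $\|p-q\|_1\ge1/(4n)$, while the laws of $n$ observations are within $1/4$ in total variation. Hence $\epsilon^*\ge1/(4n)$.

We may therefore assume $\bar\epsilon>\max(\epsilon_1,1/n)$. By continuity, (3.5) is then an equality at $\bar\epsilon$. Call its terms $x_i$, so that $\sum_{i\ge2}x_i=m=n\bar\epsilon$. Among the even indices and the odd indices $i\ge3$, one set $J$ has $\sum_Jx_i\ge m/2$. Since $q$ is non-increasing, $q(J)\le1/2$.

Take $W_i=\pm cx_i$ with independent fair signs on $J$, and $W_i=0$ elsewhere. For small $c$, stability gives the size conditions of Lemma 7.4, and $19n\le|\mu+W|\le21n$. With $z=|\mu+W|/|\mu|$,
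$$\|\mu+W-z\mu\|_1\ge\|W\|_1-|1-z|\,\mu(J)+|1-z|\,\mu(J^c)\ge cm/2 .$$
Thus $\|\overline{\mu+W}-q\|_1\ge c\bar\epsilon/42$. By Lemma 7.4, a test can exist only if $\epsilon_1+\epsilon_2>c\bar\epsilon/42$. As $\epsilon_2>\epsilon_1$, this gives $\epsilon^*\gtrsim\bar\epsilon$. ∎

## 8. Proof of Theorems 3.3 and 3.5 (lower bounds)

*Step 1: A two-point bound.* Take $q=(1/4,3/4)$ and $p=(1/4+\epsilon/2,\,3/4-\epsilon/2)$, with $\epsilon\in\{\epsilon_1,\epsilon_2\}$. The two choices of $p$ are at Kullback–Leibler divergence at most $C\Delta^2$. A test of error $\delta$ needs total divergence at least $(1-2\delta)\log\frac{1-\delta}\delta$. Therefore
$$n_{\rm cl}\ge n_{\rm id}\gtrsim\ell/\Delta^2.\tag{8.1}$$
Since $N_{\rm id}(x),N_{\rm cl}(x)\lesssim x/\Delta^2$, this settles the case where $k/\ell$ is bounded.

In Steps 2 to 4, $\delta=1/3$ and $k$ exceeds a large constant. In Steps 2 and 3 we also assume $t\le1/3$, we let $A$ be a large constant, and we put
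$$\mu=20n/k,\qquad W_i=\mu\epsilon_2\beta_i,\qquad\alpha=3\mu\epsilon_2 .$$
Here the $\beta_i$ are independent, equal to $-1$ with probability $3/4$ and to $3$ with probability $1/4$. So $\mathbf E\beta_i=0$ and $\mathbf E|\beta_i|=3/2$. By Chebyshev's inequality, with probability at least $0.99$,
$$\sum_i|W_i|\ge1.4k\mu\epsilon_2,\qquad\Big|\sum_iW_i\Big|\le0.01k\mu\epsilon_2.\tag{8.2}$$

*Step 2: Identity testing for $t\le1/3$.* Let $q$ be uniform, $1\le n\le N_{\rm id}(k)/A$ and $m=n\epsilon_2$. Then $k\alpha=60m$. By Lemma 6.2 and stability, $a(\mu,m,t)\gtrsim A^{1/4}\alpha$. So the size conditions of Lemma 7.4 hold with $\epsilon=\epsilon_2$.

On the event (8.2), inequality (7.2) shows that the perturbed law is at distance at least $1.39\epsilon_2\ge\epsilon_1+\epsilon_2$ from $q$. Lemma 7.4 gives $n_{\rm id}\gtrsim N_{\rm id}(k)$.

*Step 3: Closeness testing for $t\le1/3$.* Step 2 accounts for the first term of $N_{\rm cl}$. For the other two we add symbols that are heavy under both laws, a device from Batu et al. (2000) and Chan et al. (2014).

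Fix $\nu\ge\mu$ and a correction $(Z,Z')$. Each symbol is independently *heavy* with probability $\vartheta=\mu/(1000\nu)$, and then has intensities $(\nu,\nu)$. Otherwise its intensities are $(\mu+Z_i,\mu)$ under $\Pi_0$, and $(\mu+W_i+Z_i',\mu)$ under $\Pi_1$. The null mixture at a symbol dominates $\vartheta\,{\rm Poi}(\nu)^{\otimes2}$. So the divergences sum to at most
$$k\,\vartheta^{-1}e^{(\nu-\mu)^2/\nu}\,\|\zeta\|_{(\nu)}^2.\tag{8.3}$$

For the third term, let $L=\log(e+kt^3(t+\epsilon_2))$ and $1\le n\le k(\rho+\rho^2)/(AL)$. Use Lemma 7.1 with $\nu=\max(\mu,L)$. With $f$ as in (6.6), we have $\tau\asymp t/f(\mu L)\lesssim tA^{-1/2}$. So the total cost is at most $Cn\epsilon_1A^{-1/2}$. Since $(\nu-\mu)^2/\nu\le L$ and $n\epsilon_1^2\lesssim e^L$, the quantity (8.3) is at most
$$Ck(\tau\alpha)^2e^{-9L}/\mu\lesssim n\epsilon_1^2e^{-9L}/A\lesssim1/A .$$

The second term exceeds the first only if $k\epsilon_2^4\ge1$. In that case let $1\le n\le k^{2/3}\epsilon_2^{-4/3}/A$, so that $\mu\le1$. Take $\nu=1$ and $Z=Z'=0$. Taylor's formula gives $|\int(z-1)^jd\zeta|\le j^23^j\alpha^2$. So (8.3) is at most $Ck\alpha^4/\mu\lesssim A^{-3}$.

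In both constructions, the following three events hold together with probability at least $0.9$.

- The heavy symbols have total intensity at most $0.1k\mu$, so there are at most $0.1k$ of them (Markov's inequality).
- The bounds (8.2) hold with the sums restricted to the other symbols (Chebyshev's inequality).
- Both $\|Z\|_1$ and $\|Z'\|_1$ are at most $k\mu\epsilon_1/20$ (Markov's inequality).

On these events both total intensities exceed $10n$, and the second lies in $[0.9k\mu,1.1k\mu]$. By (7.2), the distance between the normalised vectors is at most $\epsilon_1$ under $\Pi_0$. Under $\Pi_1$ it is at least $(1.39\epsilon_2-0.1\epsilon_1)/1.1\ge\epsilon_2$. Lemma 7.3 gives $n_{\rm cl}\gtrsim N_{\rm cl}(k)$.

*Step 4: The case $t>1/3$.* By (3.6), it suffices to show $n_{\rm id}\gtrsim k/(\Delta^2\log k)$. If $\Delta>1/6$, we lower $\epsilon_1$ to $\epsilon_2/3$ and use Step 2.

Otherwise put $u=\epsilon_1-\Delta/2\in[0,1]$. To laws $p',q'$ on $k-2$ symbols associate
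$$p=\big(p'/4,\ u/2,\ 3/4-u/2\big),\qquad q=\big(q'/4,\ 0,\ 3/4\big).$$
Then $\|p-q\|_1=u+\|p'-q'\|_1/4$, and observations from $p$ can be simulated from those of $p'$. A test for $(\epsilon_1,\epsilon_2)$ therefore yields a test for $(2\Delta,6\Delta)$ on $k-2$ symbols. Step 2 gives the claim.

*Step 5: Extension to small error probabilities.* Both $N_{\rm id}(x)$ and $N_{\rm cl}(x)$ change by bounded factors when $x$ does. By the previous steps we may thus assume $k\ge\ell\ge10$. The argument is the same for the two problems.

Let $B=\lfloor\ell/10\rfloor$, and let $n'+1$ be the sample complexity with error $1/3$ on $\lfloor k/B\rfloor$ symbols. By the minimax theorem there are priors $\Pi_0$ on $H_0$ and $\Pi_1$ on $H_1$ whose mixtures for $n'$ observations are within $2/3$ in total variation. For identity testing, the two priors share one reference law. The Hellinger affinity of the mixtures is at least $1/3$, and the same holds for fewer observations.

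Form $B$ blocks of symbols, each of mass $1/B$, and fill them with independent draws from $\Pi_j$. The resulting pair lies in $H_j$. Take samples of size ${\rm Poi}(Bn'/2)$. In each block, both sample sizes are at most $n'$ with probability at least $1/4$, and their law does not depend on $j$. So the affinity of the full mixtures is at least $12^{-B}$. The two errors of any test then sum to at least $\frac12144^{-B}\ge\frac12e^{-\ell/2}$.

Suppose that a test of error $\delta$ uses $n$ observations, and let $n_1=\max(n,\ell)$. If $n_1\le Bn'/20$, then (2.1) gives a test in the Poisson model whose errors sum to at most $2\delta+4e^{-5\ell}\le6e^{1-\ell}$. This is below $\frac12e^{-\ell/2}$ for $\ell\ge10$, a contradiction. Hence $n_1\gtrsim\ell(n'+1)$. By (8.1), $n\gtrsim n_1$. The bounds of Steps 1 to 4 on $n'+1$ complete the proof. ∎
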